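\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{notation*}{Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IA}{\mathbb A}
\newcommand{\IK}{\mathbb K}
\newcommand{\IF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mc}{\mathcal}
\newcommand{\kb}{\overline{\kappa}}
\DeclareMathOperator{\hhh}{H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Divisors swept out by affine lines in log Calabi-Yau varieties}
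\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The relative BPS state counts of Gross-Pandharipande-Siebert are virtual
counts of affine lines in a log Calabi-Yau surface. In higher dimension,
affine lines are expected to sweep out divisors. We determine how large
these divisors are. Let $U$ be the complement of a simple normal crossing
anticanonical divisor in a smooth projective $n$-fold, and let $T$ be the
connected automorphism group of the pair. If $U$ is affine, we prove that
removing finitely many divisors covered by affine lines raises the log
Kodaira dimension of $U$ from $0$ to $n-\dim T$, the largest possible
value. In particular, for every smooth anticanonical divisor in a Fano
manifold of dimension at least two, maximally tangent rational curves
sweep out a big divisor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Relative BPS state counts and affine lines}

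We work over $\IC$. Let $S$ be a Del Pezzo surface with a smooth
anticanonical curve $E$. A map $\IP^1\to S$ of maximal tangency with $E$ is
the same as a non-constant map $\IA^1\to S\setminus E$.
Gross-Pandharipande-Siebert \cite{GPS} extracted relative BPS state counts
from the Gromov-Witten theory of such maps and conjectured that they are
integers. Van Garrel-Wong-Zaimi \cite{vGWZ} deduced this conjecture for
toric $S$ from the relation between relative and local invariants. The
surface case is now well understood. That relation is proven in
\cite{vGGR}, and the dependence on the point of contact is studied in
\cite{CvGKT}. Bousseau \cite{Bou} proved the Gromov-Witten form of
Takahashi's conjecture \cite{Tak}, and Zhao \cite{Zhao} recently proved the
associated divisibility conjecture for moduli of sheaves on every Del Pezzo
surface.

Behind these results is the expectation that a log Calabi-Yau variety
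contains many affine lines, and that they measure how far it is from being
a torus. In dimension $n$, the space of maximally tangent rational curves
has virtual dimension $n-2$, so the curves should sweep out divisors.
Virtual counts say little about these divisors. The boundary may contain
rational curves once $n\geq3$, and the virtual class may then be carried by
maps into the boundary. Moreover, the counts are known only for special
targets. This paper concerns the curves themselves, in every dimension and
with no genericity assumption.

\subsection{Affine log Calabi-Yau varieties}

The following definition extends the one for surfaces in \cite{GPS,vGWZ}.
We abbreviate simple normal crossing to snc.

\begin{defn}
Let $X$ be a smooth connected projective variety and let $D\subset X$ be a
reduced snc divisor. We call $(X,D)$ an \emph{affine log Calabi-Yau pair}
if $K_X+D$ is numerically trivial and $U:=X\setminus D$ is affine.
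\end{defn}

Every Fano manifold with an snc anticanonical divisor is an example.

\begin{defn}
An \emph{affine line} in $U$ is the image, possibly singular, of a
non-constant morphism $\IA^1\to U$. A prime divisor $Y\subset U$ is
\emph{ruled} if a general point of $Y$ lies on an affine line contained in
$Y$.
\end{defn}

Write $\kb$ for the log Kodaira dimension, so that $\kb(U)=0$. It can only
increase when a divisor is removed, and the increase is an intrinsic
measure of the size of that divisor. There is one evident constraint. Let
$T$ be the identity component of $\Aut(X,D)$. It is a torus, with Lie
algebra
\[
\hhh^0\bigl(X,T_X(-\log D)\bigr)\cong
\hhh^0\bigl(X,\Omega_X^{n-1}(\log D)\bigr),
\]
and it preserves every ruled divisor. Hence
\begin{equation}
\kb(U\setminus Z)\leq n-\dim T\label{eq:upper}
\end{equation}
for every finite union $Z$ of ruled divisors (see lemma \ref{lem:basic}).

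\subsection{Main result}

We prove that there is no other constraint.

\begin{thm}\label{thm:main}
Let $(X,D)$ be an affine log Calabi-Yau pair of dimension $n$. Then there
is a finite union $Z\subset U$ of ruled divisors such that
\[
\kb(U\setminus Z)=n-\dim T.
\]
The logarithmic Iitaka fibration of $U\setminus Z$ is birational to the
quotient by $T$.
\end{thm}

So the affine lines recover the whole field of $T$-invariant rational
functions, through the log canonical ring of $U\setminus Z$. For the direct
generalization of the pairs in \cite{vGWZ}, the torus is trivial.

\begin{cor}\label{cor:fano}
Let $X$ be a Fano manifold of dimension $n\geq2$ and let $D$ be any smooth
anticanonical divisor. Then $X$ contains a big divisor each of whose
components is swept out by rational curves that meet $D$ at a single point,
with a single branch. Its complement in $X\setminus D$ is of log general
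type.
\end{cor}

Discrete symmetries have the opposite effect to continuous ones.

\begin{cor}\label{cor:dense}
Let $(X,D)$ be an affine log Calabi-Yau pair. If $T$ is trivial and
$\Aut(U)$ is infinite, then $U$ contains infinitely many ruled divisors. In
particular, the affine lines are Zariski dense in $U$.
\end{cor}

Finally, the theorem extends to affine minimal models of any log Kodaira
dimension.

\begin{cor}\label{cor:nef}
Let $X$ be a smooth projective $n$-fold and let $D$ be a reduced snc
divisor such that $U=X\setminus D$ is affine and $K_X+D$ is nef. Then
$K_X+D$ is semiample. Let $r$ be the dimension of the torus $T$ of the
geometric generic fiber of the associated fibration. Then
$\kb(U\setminus Z)=n-r$ for some finite union $Z$ of ruled divisors.
\end{cor}

Two examples show the limits of theorem \ref{thm:main}. The surface
$\{xy=1+z\}\subset\IA^2\times\Gm$ has $T=\Gm$ and contains exactly two
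affine lines. Their complement is
$\Gm\times(\IP^1\setminus\{0,-1,\infty\})$. So affine lines need not be
Zariski dense, even if $U$ is not a torus. Next, a free quotient of an
abelian variety has no rational curves and may have no vector fields. So
the hypothesis that $U$ is affine cannot simply be omitted.

One expects the affine lines to be Zariski dense in the setting of
corollary \ref{cor:fano}. We do not prove this. Nor do we prove that any
virtual count is non-zero.

\subsection{Relationship to earlier existence results}

For surfaces, the existence of affine lines is studied by Chen-Zhu
\cite{CZ}, in addition to the works above. In higher dimension, the cone
theorems of Lu-Zhang \cite{LZ} and Svaldi \cite{Sva} produce an affine line
in some stratum of $(X,D)$ when $K_X+D$ is not nef. This hypothesis fails
for Calabi-Yau pairs. When $D$ has a zero-dimensional stratum, virtual
counts of affine lines define the canonical wall structure of Gross-Siebert
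\cite{GS}, which Arg\"uz-Gross \cite{AG} compute for blow ups of toric
varieties. For such blow ups, ruled divisors can be written down from the
toric model. Theorem \ref{thm:main} requires neither a toric model nor a
zero-dimensional stratum, and $X$ need not be rational.

\subsection{Relationship to earlier methods}

Several ideas in the proof are borrowed. Rational curves on which the log
tangent bundle is trivial, and their \'etale evaluation maps, are used by
Keel-Yu \cite{KY} to construct mirror algebras. Lemma \ref{lem:good} is a
version of their smoothness results. Pulling back the volume form along
families of rational curves follows Voisin's construction of
$K$-correspondences \cite{Voi}. Lemma \ref{lem:rescale} is an algebraic
form of Brody's reparametrization, close to Jelonek's theorem on non-proper
polynomial maps \cite{Jel}. The passage from local to global symmetries is
modeled on Nomizu's theorem on Killing fields \cite{Nom}, and the
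continuation along rational curves on the work of Hwang-Mok \cite{HM}.

What we add is that the velocities of these curves form a multivalued frame
whose structure functions are algebraic over the function field of the log
canonical model of $U\setminus Z$. If that field is small, then the frame
has many symmetries.

\subsection{Outline}

The proof of theorem \ref{thm:main} has three parts. In section
\ref{sec:curves}, we construct $n$-dimensional families of maps from a
fixed punctured line to $U$. Their velocities are multivalued vector fields
on $U$. In section \ref{sec:integrality}, we show that these fields have
poles only along ruled divisors, and we deduce in lemma \ref{lem:structure}
where their structure functions lie. In section \ref{sec:symmetries}, we
construct the local vector fields that commute with them and extend these
to $X$. This proves the theorem. The corollaries are proven at the end.

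\section{Rational curves}\label{sec:curves}

\begin{notation*}
A \emph{log form} on a smooth variety $V$ is a global differential form
with logarithmic poles on an snc compactification of $V$. Log forms do not
depend on the compactification, are preserved by pull back, and satisfy the
K\"unneth formula. We refer to \cite[chapter 11]{Iit} for log forms, log
pluricanonical forms and $\kb$. We fix a closed embedding $U\subset\IA^N$,
with coordinates $x_1,\dots,x_N$, and we set $\mc T:=T_X(-\log D)$.
\end{notation*}

The first lemma does not need the Calabi-Yau condition.

\begin{lem}\label{lem:klt}
Let $D$ be a reduced snc divisor with affine complement $U$ in a smooth
projective variety $X$. Then there are an effective $\Q$-divisor $\Delta$
and an ample $\Q$-divisor $A$ such that $(X,\Delta)$ is klt and
$D\sim_\Q\Delta+A$.
\end{lem}

\begin{proof}
Choose an snc compactification $X'$ of $U$ that has morphisms
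$\mu:X'\to X$ and $\varphi:X'\to\IP^N$ extending the two embeddings of $U$.
Let $H_0$ and $H_1$ be the pull backs of the hyperplane at infinity and of
a general hyperplane. Since $U$ is closed in $\IA^N$, the support of $H_0$
is all of $X'\setminus U$.

Write $K_{X'}+D'=\mu^*(K_X+D)$. Then $D'$ is supported in $X'\setminus U$
and has coefficients at most $1$. For small rational $\varepsilon>0$, the
divisor $D'+\varepsilon(H_1-H_0)$ thus has snc support and coefficients
less than $1$. Its push forward $\Delta_0$ is effective. As $H_1-H_0$ is
principal, $\Delta_0\sim_\Q D$ and $(X,\Delta_0)$ is klt.

The divisor $\mu_*H_1$ is big, so $\mu_*H_1\sim_\Q A_0+G$ with $A_0$ ample
and $G$ effective. For rational $0<\varepsilon'\ll\varepsilon$, take
$\Delta=\Delta_0-\varepsilon'\mu_*H_1+\varepsilon'G$ and
$A=\varepsilon'A_0$.
\end{proof}

From now until the proofs of the corollaries, $(X,D)$ is an affine log
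Calabi-Yau pair of dimension $n\geq1$. By lemma \ref{lem:klt}, there is a
klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. By Zhang's theorem
\cite{Zhang}, $X$ is therefore rationally connected. Hence $X$ is simply
connected \cite[corollary 4.18]{Deb}, and the numerically trivial line
bundle $\mc O_X(K_X+D)$ is trivial. We fix a generator $\Omega$ of it. This
is a nowhere vanishing log $n$-form on $U$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item Let $B$ be an irreducible variety and let $F:B\times\IA^1\to U$ be
non-constant on a general fiber $\{b\}\times\IA^1$. Then $F$ is not
dominant.
\item A very general point of $U$ lies on no affine line. There are at most
countably many ruled divisors, and each is the closure of the image of a
map $F$ as in (1).
\item The group $T$ is a torus, and \eqref{eq:upper} holds.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $B$ is smooth. Since $\IA^1$ has no non-zero log
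$1$-form, the log form $F^*\Omega$ is pulled back from $B$. So its
contraction with the coordinate field $\partial_t$ vanishes. If $F$ were
dominant, it would be a submersion at a general point. There we would get
$dF(\partial_t)=0$, contrary to the assumption.

(2) The non-constant maps $\IA^1\to U$ are parametrized by countably many
irreducible varieties. By (1), the closure of the locus swept out by each
of them is a proper closed subvariety of $U$. As $\IC$ is uncountable, a
ruled divisor is contained in one of these subvarieties, so it equals one
of them.

(3) The group $T$ is linear, because $\hhh^1(X,\mc O_X)=0$. It contains no
additive group by (1), so it is a torus. The $T$-orbit of a ruled divisor
is countable by (2), hence has a single element. Thus $T$ acts faithfully
on $U\setminus Z$, which therefore has a dense open subset of the form
$T\times V$. It follows that
\[
\kb(U\setminus Z)\leq\kb(T\times V)=\kb(V)\leq n-\dim T.\qedhere
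\]
\end{proof}

All of our affine lines come from the next lemma.

\begin{lem}\label{lem:rescale}
Let $O\supset\IC$ be a discrete valuation ring with fraction field $K$ and
residue field $k$. Let $Q\in\IC[t]$ satisfy $Q(0)\neq0$, and let
$P_1,\dots,P_N\in K[t]$ be such that
\[
g:=(P_1/Q,\dots,P_N/Q)
\]
satisfies the equations of $U$. Assume that $g(0)\in U(O)$, and that some
$P_j$ is not in $O[t]$. Then there are a finite extension $k'$ of $k$ and a
non-constant morphism $\IA^1_{k'}\to U_{k'}$ that sends $0$ to the
reduction of $g(0)$.
\end{lem}

\begin{proof}
Let $v$ be the valuation and write $P_j=\sum_iP_{ji}t^i$. By assumption all
$P_{j0}$ are in $O$, and
\[
\rho:=\max_{j,\ i\geq1}\frac{-v(P_{ji})}{i}>0.
\]
After a finite extension of $K$, there is an element $c$ with $v(c)=\rho$.
All the polynomials $P_j(ct)$ then have integral coefficients, and one of
them has non-constant reduction. The reduction of $Q(ct)$ is the non-zero
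constant $Q(0)$. So $g(ct)$ reduces to a non-constant tuple of polynomials,
which still satisfies the equations of $U$.
\end{proof}

Recall that $f:\IP^1\to X$ is \emph{free} if $f^*T_X$ is globally
generated, and \emph{very free} if $f^*T_X$ is ample. The non-constant free
maps form a smooth open subscheme $\mc H$ of $\Hom(\IP^1,X)$, and the
evaluation map $\mc H\times\IP^1\to X$ is smooth. Since $X$ is rationally
connected, any finite subset of $X$ lies on a very free curve. See
\cite[chapter 4]{Deb} for these facts.

\begin{defn}
A non-constant map $f:\IP^1\to X$ is \emph{good} if $f^*D$ is a reduced
divisor and $f^*\mc T$ is trivial.
\end{defn}

If $\Sigma:=f^*D$ is reduced, then $f$ meets $D$ transversally at smooth
points of $D$. In that case there is an exact sequence
\begin{equation}
0\longrightarrow f^*\mc T\longrightarrow f^*T_X\longrightarrow
f^*\mc O_X(D)|_\Sigma\longrightarrow0.\label{eq:sequence}
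\end{equation}
On global sections, the right hand map is the differential of
$f\mapsto f^*D$. By \eqref{eq:sequence}, good maps are free. They form an
open subset of $\mc H$.

\begin{lem}\label{lem:good}
The good maps are dense in $\mc H$.
\end{lem}

\begin{proof}
Fix a component of $\mc H$. Since the evaluation map is smooth, the pull
back of $D$ to $\mc H\times\IP^1$ is reduced. Hence there is a dense open
subset $H$ of the component on which $f^*D$ is reduced, say of degree $m$,
and $f(0)\in U$. Consider
\[
\Phi:H\longrightarrow U\times\Sym^m\IP^1,\qquad f\longmapsto(f(0),f^*D).
\]
We claim that the fiber over $(x,\Sigma)$ is finite if $x$ lies on no
affine line.

Let $a$ bound the pole orders of the functions $x_j$ along $D$. The fiber
injects into the affine algebraic set of those tuples in
$\hhh^0(\IP^1,\mc O(a\Sigma))^N$ that satisfy the equations of $U$ and take
the value $x$ at $0$. If this set were infinite, it would contain an affine
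curve. Lemma \ref{lem:rescale}, applied to the valuation at a point at
infinity of that curve, would give an affine line through $x$. This proves
the claim.

The map $f\mapsto f(0)$ is dominant. So $\Phi$ is generically finite onto
its image, by the claim and lemma \ref{lem:basic}(2). At a general $f$, its
differential is then injective. By \eqref{eq:sequence}, this says that no
non-zero section of $f^*\mc T$ vanishes at $0$. Thus every line bundle
summand of $f^*\mc T$ has degree at most $0$. Since $\deg f^*\mc T=0$, the
bundle is trivial.
\end{proof}

Fix a finite set $\Sigma\subset\IP^1$. By a \emph{good family} we mean a
connected component $M$ of the scheme of good maps with $f^*D=\Sigma$.
Since $\hhh^1(f^*\mc T)=0$, sequence \eqref{eq:sequence} shows that $M$ is
a smooth quasi-projective variety of dimension $n$, with tangent space
$\hhh^0(f^*\mc T)$ at $f$. Let
\[
F:M\times\IP^1\longrightarrow X
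\]
be the universal map. The triviality of $f^*\mc T$ has two consequences.
\begin{itemize}
\item For $t\notin\Sigma$, the map $\ev_t:=F(\,\cdot\,,t):M\to U$ is
\'etale.
\item The map $F$ is a submersion everywhere. Indeed, at $(f,t)$ with
$t\in\Sigma$, the image of $dF$ contains the tangent space of $D$ and the
transversal direction $df(T_t\IP^1)$.
\end{itemize}

\begin{lem}\label{lem:enough}
\begin{enumerate}
\item There are a point $x\in U$ and good maps $f_1,\dots,f_n$ with
$f_i(0)=x$ such that $f_1'(0),\dots,f_n'(0)$ is a basis of $T_xX$.
\item Let $Y\subset X$ be a prime divisor, and let $Y_0\subset Y$ and
$X_0\subset X$ be dense open subsets. Then some good map meets both $Y_0$
and $X_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $f$ is very free, then $\hhh^1(f^*T_X\otimes\mc O(-2))=0$. So the
map $f\mapsto f'(0)$, from very free maps to the total space of $T_X$, is
smooth. By lemma \ref{lem:good}, the vectors $f'(0)$ with $f$ good contain
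a dense open subset of that total space. Take $x$ general.

(2) Choose a very free map through a point of $Y_0$ and a point of
$X_0\setminus Y$. It is not contained in $Y$. Hence every map close to it
in the classical topology meets both $Y_0$ and $X_0$. By lemma
\ref{lem:good}, some of these maps are good.
\end{proof}

\section{Integrality}\label{sec:integrality}

Fix an algebraic closure $\IK$ of $\IC(X)$. Derivations extend uniquely to
algebraic extensions, so
\[
\Der_\IC(\IK)=\Der_\IC(\IC(X))\otimes_{\IC(X)}\IK.
\]

Let $M$ be a good family with $0\notin\Sigma$. The assignment
$f\mapsto f'(0)$ is a section of $\ev_0^*T_U\cong T_M$, that is, a vector
field $\zeta_M$ on $M$. We view $\IC(M)$ as a finite extension of $\IC(X)$
through $\ev_0$. Every embedding $\IC(M)\to\IK$ over $\IC(X)$ turns
$\zeta_M$ into a derivation of $\IK$.

\begin{defn}
A \emph{velocity field} is a derivation of $\IK$ obtained in this way from
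some good family and some embedding.
\end{defn}

Galois conjugates of velocity fields are velocity fields. Moreover, there
are velocity fields
\[
\zeta_1,\dots,\zeta_n
\]
that form a $\IK$-basis of $\Der_\IC(\IK)$. To see this, let $M_i$ be the
good family containing the map $f_i$ of lemma \ref{lem:enough}(1). The
component of $M_1\times_U\dots\times_UM_n$ through $(f_1,\dots,f_n)$ is
\'etale over $U$, and the $n$ vector fields are independent at that point.
Embed the function field of this component in $\IK$. We fix such a basis.

\begin{notation*}
For a finite union $Z$ of ruled divisors, choose an snc compactification
$(X_Z,D_Z)$ of $U\setminus Z$. Let $E_Z$ be the zero divisor of $\Omega$ as
a section of $K_{X_Z}+D_Z$. It is supported in $D_Z$. Set
\[
X_Z^\circ:=X_Z\setminus E_Z,\qquad
\mc T_Z:=T_{X_Z}(-\log D_Z)|_{X_Z^\circ},\qquad
R_Z:=\hhh^0(X_Z^\circ,\mc O).
\]
Let $P$ be a prime divisor of $X_Z^\circ$. An element of $\IK$ is
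\emph{integral over $P$} if it lies in every valuation ring $O$ of $\IK$
that extends the local ring of $P$. A derivation of $\IK$ is \emph{integral
over $P$} if it lies in $\mc T_Z\otimes O$ for every such $O$.
\end{notation*}

The form $\Omega$ trivializes $\det\mc T_Z^\vee$. The ring $R_Z$ consists
of the rational functions $g$ such that $g\,\Omega^{\otimes m}$ is a log
pluricanonical form on $U\setminus Z$ for some $m\geq1$. So $R_Z$ grows
with $Z$, and its transcendence degree is $\kb(U\setminus Z)$.

We use the following standard fact twice. Let $P$ be a component of
$D_Z\cap X_Z^\circ$, and let $O'$ be a discrete valuation ring extending
its local ring to a finite extension of $\IC(X)$. A local equation of $P$
is a unit times a power of a uniformizer of $O'$, and the characteristic is
zero. Therefore
\begin{equation}
\mc T_Z\otimes O'=
\{\text{derivations that preserve $O'$ and its maximal ideal}\}.
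\label{eq:tame}
\end{equation}
Dually, the forms with logarithmic poles at $O'$ are generated by the pull
backs of those at $P$.

\begin{lem}\label{lem:poles}
Let $\zeta$ be a velocity field. There is a finite union $Z_\zeta$ of ruled
divisors such that, for all $Z\supset Z_\zeta$, the field $\zeta$ is
integral over every prime divisor of $X_Z^\circ$.
\end{lem}

\begin{proof}
Let $\zeta$ come from the good family $M$. Call a prime divisor
$Y\subset U$ \emph{polar} if some $\zeta(x_j)$ has a pole at a valuation of
$\IC(M)$ over $Y$. There are finitely many polar divisors. We first show
that they are ruled.

Let $O'\subset\IC(M)$ be the ring of such a valuation. Over $\IC(M)$, the
universal map has coordinates $g_j=P_j/Q$, where $Q\in\IC[t]$ vanishes only
on $\Sigma$. The point $g(0)$ is in $U(O')$ and reduces to the generic
point of $Y$. For some $j$, the element $g_j'(0)=\zeta(x_j)$ is not in
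$O'$, so $P_j\notin O'[t]$. Apply lemma \ref{lem:rescale} and spread out
the result. This gives an irreducible variety $B$ and a map
$B\times\IA^1\to U$, non-constant on fibers, such that $B\times\{0\}$
dominates $Y$. The closure of the image is irreducible and contains $Y$. By
lemma \ref{lem:basic}(1), it equals $Y$. So $Y$ is ruled.

Let $Z_\zeta$ be the union of the polar divisors, let $Z\supset Z_\zeta$,
and let $P$ be a prime divisor of $X_Z^\circ$. If $P$ meets $U\setminus Z$,
then it is not polar. As the forms $dx_j$ generate $\Omega^1_U$, the field
$\zeta$ is integral over $P$.

It remains to treat the case $P\subset D_Z$. The form $F^*\Omega$ is a log
form on $M\times(\IP^1\setminus\Sigma)$. By the K\"unneth formula,
\[
F^*\Omega=\beta+\sum_i\theta_i\wedge\alpha_i,
\]
where $\beta$ and the $\alpha_i$ are log forms on $M$, and the $\theta_i$
are log $1$-forms on $\IP^1\setminus\Sigma$. Contract with $\partial_t$ and
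restrict to $M\times\{0\}$. This gives
\[
\iota_\zeta\ev_0^*\Omega=\sum_i\theta_i(\partial_t)|_{t=0}\;\alpha_i.
\]
So $\iota_\zeta\ev_0^*\Omega$ is a log form on $M$. It thus has at most
logarithmic poles at every divisorial valuation of $\IC(M)$. By
\eqref{eq:tame}, it lies in $\bigwedge^{n-1}\mc T_Z^\vee\otimes O'$ for
every valuation ring $O'$ of $\IC(M)$ over $P$. Contraction with $\Omega$
is an isomorphism $\mc T_Z\cong\bigwedge^{n-1}\mc T_Z^\vee$. Hence
$\zeta\in\mc T_Z\otimes O'$.
\end{proof}

Choose a finite union $Z_0$ of ruled divisors for which
\[
d:=\kb(U\setminus Z_0)
\]
is maximal. Let $\IF\subset\IK$ be the algebraic closure of the fraction
field of $R_{Z_0}$. It has transcendence degree $d$. By maximality, it is
also the algebraic closure of the fraction field of $R_Z$ for every
$Z\supset Z_0$.

\begin{lem}\label{lem:structure}
\begin{enumerate}
\item Every velocity field maps $\IF$ to $\IF$.
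\item Every velocity field is an $\IF$-linear combination of
$\zeta_1,\dots,\zeta_n$.
\item We have $[\zeta_i,\zeta_j]=\sum_kc_{ij}^k\zeta_k$ with all
$c_{ij}^k\in\IF$.
\end{enumerate}
\end{lem}

\begin{proof}
Each assertion involves finitely many velocity fields at a time. Choose
$Z\supset Z_0$ so large that lemma \ref{lem:poles} applies to all of them.
Call a prime divisor $P$ of $X_Z^\circ$ \emph{horizontal} if no non-zero
element of $R_Z$ vanishes on it. Every valuation of $\IK$ over a horizontal
divisor is trivial on $\IF$. We use the following criterion:
\begin{equation}
c\in\IK\text{ is integral over all horizontal divisors}
\quad\Longrightarrow\quad c\in\IF.\label{eq:criterion}
\end{equation}
To prove it, consider the minimal polynomial of $c$ over $\IC(X)$. On
$X_Z^\circ$, its coefficients have poles only along finitely many prime
divisors, none of them horizontal. Some non-zero $g\in R_Z$ vanishes on all
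of these divisors. Multiplication by a power of $g$ takes each coefficient
into $R_Z$. So $c$ is algebraic over the fraction field of $R_Z$.

(1) For $g\in R_Z$, the form $dg$ is a section of $\mc T_Z^\vee$. So
$\zeta(g)\in\IF$, by lemma \ref{lem:poles} and \eqref{eq:criterion}. The
assertion for quotients of such functions, and then for elements algebraic
over them, follows by differentiation.

(2) For the same reason, the value of $\Omega$ on any $n$ velocity fields
is in $\IF$. In particular,
\[
\delta:=\Omega(\zeta_1,\dots,\zeta_n)\in\IF^\times.
\]
The assertion follows from Cramer's rule.

(3) Let $P$ be horizontal and let $O$ be a valuation ring of $\IK$ over it.
Then $\delta$ is a unit of $O$, so $\zeta_1,\dots,\zeta_n$ is an $O$-basis
of $\mc T_Z\otimes O$. By \eqref{eq:criterion}, it suffices to prove that
\begin{equation}
[\zeta_i,\zeta_j]\in\mc T_Z\otimes O.\label{eq:bracket}
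\end{equation}
Let $L\subset\IK$ be a finite Galois extension of $\IC(X)$ over which the
$\zeta_i$ are defined. There are two cases.

If $P\subset D_Z$, then $\mc T_Z\otimes(O\cap L)$ is closed under brackets
by \eqref{eq:tame}, and \eqref{eq:bracket} follows.

If $P\not\subset D_Z$, then differentiation could create poles through
ramification. We show that the $\zeta_i$ are unramified over $P$. Let
$\sigma$ be in the inertia group $I$ of $O\cap L$. By (2), applied to the
velocity field $\sigma\zeta_i$,
\[
\sigma\zeta_i-\zeta_i=\sum_ja_{ij}\zeta_j
\qquad\text{with } a_{ij}\in\IF.
\]
Since $\sigma$ acts trivially on the residue field, the $a_{ij}$ are in the
maximal ideal of $O$. The valuation is trivial on $\IF$, so they vanish.
Therefore $\zeta_i\in\mc T_Z\otimes(O\cap L^I)$. The ring $O\cap L^I$ is
unramified over the local ring of $P$. Hence
$\mc T_Z\otimes(O\cap L^I)$ is the module of all its derivations, which is
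closed under brackets. This proves \eqref{eq:bracket}.
\end{proof}

In view of \eqref{eq:upper}, we must show that $\dim T\geq n-d$. The next
section does this by constructing $n-d$ independent sections of $\mc T$.

\section{Symmetries}\label{sec:symmetries}

Choose algebraically independent $g_1,\dots,g_d\in R_{Z_0}$. Let $L$ be as
in the last proof. Choose a dense Zariski open set $X_0\subset U$ with the
following properties.
\begin{itemize}
\item The map $(g_1,\dots,g_d):X_0\to\IA^d$ is defined and smooth.
\item The normalization $W$ of $X_0$ in $L$ is \'etale over $X_0$.
\item The fields $\zeta_1,\dots,\zeta_n$ form a frame of $T_W$.
\end{itemize}
Let $\mc V\subset T_{X_0}$ be the common kernel of $dg_1,\dots,dg_d$. It is
a subbundle of rank $n-d$. The differential of an element of $\IF$ is a
linear combination of the $dg_l$. So local sections of $\mc V$ annihilate
every holomorphic branch of an element of $\IF$.

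We now use the classical topology. A local section of $\ev_0:M\to U$ turns
$\zeta_M$ into a holomorphic vector field on an open subset of $U$. We call
this a \emph{branch} of a velocity field. Let $\mc G$ be the sheaf on $X_0$
of those holomorphic sections of $\mc V$ that commute with all branches of
all velocity fields.

\begin{lem}\label{lem:local}
The sheaf $\mc G$ is a local system of rank $n-d$.
\end{lem}

\begin{proof}
Work on a ball in $X_0$ and choose a section of $W$ over it, so that
$\zeta_1,\dots,\zeta_n$ becomes a frame on the ball. A branch of $\zeta_M$
on a connected open subset of the ball determines a component of
$M\times_UW$. The function field of this component embeds in $\IK$ over
$L$. By lemma \ref{lem:structure}(2), the branch therefore equals
$\sum_ia_i\zeta_i$, where the $a_i$ are annihilated by $\mc V$. So a
section of $\mc V$ is in $\mc G$ if and only if it commutes with
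$\zeta_1,\dots,\zeta_n$.

Define a holomorphic connection on the tangent bundle of the ball by
\[
\nabla_{\zeta_i}\eta:=[\zeta_i,\eta].
\]
Let $\eta$ be a section of $\mc V$. By lemma \ref{lem:structure}(1),
\[
[\zeta_i,\eta](g_l)=-\eta(\zeta_i(g_l))=0.
\]
So $\nabla$ preserves $\mc V$. By the Jacobi identity and lemma
\ref{lem:structure}(3), its curvature on $\mc V$ is
\begin{align*}
\bigl([\nabla_{\zeta_i},\nabla_{\zeta_j}]
-\nabla_{[\zeta_i,\zeta_j]}\bigr)\eta
&=\Bigl[\sum_kc_{ij}^k\zeta_k,\eta\Bigr]-\sum_kc_{ij}^k[\zeta_k,\eta]\\
&=-\sum_k\eta(c_{ij}^k)\,\zeta_k=0.
\end{align*}
On the ball, $\mc G$ is thus the sheaf of flat sections of a flat
connection on $\mc V$.
\end{proof}

Let $Y$ be a divisorial component of $X\setminus X_0$. This includes every
component of $D$. Denote by $Y_0$ the set of smooth points of $Y$ that lie
on no other component of $X\setminus X_0$.

\begin{lem}\label{lem:extend}
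There is a ball $B_Y\subset X$ around a point of $Y_0$ such that
$B_Y\setminus Y\subset X_0$, the local system $\mc G$ is constant on
$B_Y\setminus Y$, and its sections there extend to holomorphic vector
fields on $B_Y$. If $Y\subset D$, then the extensions are tangent to $Y$.
\end{lem}

\begin{proof}
By lemma \ref{lem:enough}(2), there is a good map $f$ with $f(t_0)\in X_0$
and $f(t_1)\in Y_0$ for some $t_0,t_1$. After a reparametrization,
$t_0,t_1\neq\infty$. Let $M$ be the good family containing $f$, with
universal map $F$.

Let $\eta$ be a germ of a section of $\mc G$ at $f(t_0)$. Since $\ev_{t_0}$
is \'etale, $\eta$ lifts to a vector field on a ball $B\subset M$ around
$f$. Extend this lift to a field $\tilde\eta$ on $B\times\IP^1$ that is
independent of $t$ and has no component along $\IP^1$.

We first claim that
\begin{equation}
dF(\tilde\eta)=\eta\circ F\qquad\text{near }(f,t_0).\label{eq:related}
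\end{equation}
Near $(f,t_0)$, the map $\Psi(h,t):=(h(t),t)$ is a local biholomorphism
$M\times\IC\to X\times\IC$. It carries $\partial_t$ to a field
$\partial_t+\xi_t$, where $\xi_t$ is tangent to $X$. For fixed $t$, the
field $\xi_t$ is a branch of a velocity field, namely of the one attached
to the good family $\{s\mapsto h(s+t):h\in M\}$. Hence $(\eta,0)$ commutes
with $\partial_t+\xi_t$. Its pull back by $\Psi$ then commutes with
$\partial_t$, and it agrees with $\tilde\eta$ at $t=t_0$. So this pull back
equals $\tilde\eta$, which proves \eqref{eq:related}.

Recall that $F$ is a submersion on all of $B\times\IP^1$. The field
$\tilde\eta$ descends locally to $X$ if and only if the homomorphism of
vector bundles
\[
\ker dF\longrightarrow F^*T_X,\qquad
\nu\longmapsto dF([\tilde\eta,\nu]),
\]
vanishes. By \eqref{eq:related}, it vanishes near $(f,t_0)$. It is
holomorphic, so it vanishes on the connected manifold $B\times\IP^1$.
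Therefore, for every $t\in\IP^1$, the germ of $\tilde\eta$ at $(f,t)$
descends to a germ $\eta_t$ of a holomorphic vector field at $f(t)$. If
$f(t)\in D$, then $\eta_t$ is tangent to $D$, because $\tilde\eta$ is
tangent to $F^{-1}(D)=B\times\Sigma$.

The set $f^{-1}(X\setminus X_0)$ is finite. Choose a path from $t_0$ to
$t_1$ that meets it only at $t_1$. The germs $\eta_t$ form an analytic
continuation of $\eta$ along the image of this path. Until the end point is
reached, this continuation agrees with parallel transport in $\mc G$, by
the uniqueness of analytic continuation.

Now let $\eta$ run through a basis of the stalk of $\mc G$ at $f(t_0)$. The
germs $\eta_{t_1}$ are $n-d$ holomorphic vector fields on a small ball
$B_Y$ around $f(t_1)$. They form a basis of $\mc G$ near some point of
$B_Y\setminus Y$. Since $B_Y\setminus Y$ is connected, they form a basis of
$\mc G$ on all of it.
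\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Since $X$ is simply connected, $\pi_1(X_0)$ is normally generated by one
small loop around each divisorial component $Y$ of $X\setminus X_0$. By
lemma \ref{lem:extend}, these loops act trivially on $\mc G$. So $\mc G$ is
constant, and $\dim\hhh^0(X_0,\mc G)=n-d$ by lemma \ref{lem:local}.

Let $\eta\in\hhh^0(X_0,\mc G)$. Consider the set of points of $Y_0$ across
which $\eta$ extends holomorphically. It is open, and it is non-empty by
lemma \ref{lem:extend}. It is also closed. Indeed, in a chart where
$Y=\{z_1=0\}$, the Laurent coefficients of $\eta$ with respect to $z_1$ are
holomorphic functions on $Y$, and the identity theorem applies to them.
Since $Y_0$ is connected, $\eta$ extends across all of $Y_0$.

Thus $\eta$ is holomorphic outside a subset of codimension at least two in
$X$, and hence on $X$. It is algebraic because $X$ is projective. It is
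tangent to each component of $D$ along a non-empty open subset, and so
everywhere. We conclude that
\[
\hhh^0(X_0,\mc G)\subset\hhh^0(X,\mc T),
\]
whence $n-d\leq\dim T$. Together with \eqref{eq:upper}, this gives
$\kb(U\setminus Z_0)=d=n-\dim T$.

The inclusion above is therefore an equality. So $g_1,\dots,g_d$ are
$T$-invariant. The field $\IC(X)^T$ has transcendence degree $d$, and it is
algebraically closed in $\IC(X)$ because $T$ is connected. Hence
$\IC(X)^T=\IF\cap\IC(X)$, which is the function field of the base of the
logarithmic Iitaka fibration of $U\setminus Z_0$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:fano}]
Since $X$ is Fano, it has no holomorphic forms of positive degree. So the
residue sequence gives an exact sequence
\[
0\longrightarrow\hhh^0\bigl(X,\Omega_X^{n-1}(\log D)\bigr)\longrightarrow
\hhh^0(D,\Omega_D^{n-2})\longrightarrow\hhh^1(X,\Omega_X^{n-1}).
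\]
For $n\geq3$, the middle term vanishes by the Lefschetz hyperplane theorem.
For $n=2$, the curve $D$ is connected and the last map sends $1$ to a
non-zero multiple of $[D]$. In both cases $T$ is trivial. So theorem
\ref{thm:main} gives a $Z$ with $\kb(U\setminus Z)=n$.

Let $\overline Z$ be the closure of $Z$ in $X$. Log pluricanonical forms on
$U\setminus Z$ are sections of multiples of
$K_X+D+\overline Z\sim\overline Z$. So $\overline Z$ is big. Finally, the
closure of an affine line meets $D$ at one point, with one branch.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:dense}]
Suppose that there are only finitely many ruled divisors, and let $Z$ be
their union. Then $\Aut(U)$ acts faithfully on $U\setminus Z$, which is of
log general type by theorem \ref{thm:main}. A variety of log general type
has a finite automorphism group \cite[chapter 11]{Iit}. This contradicts
the assumption.
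\end{proof}

\begin{proof}[Proof of corollary \ref{cor:nef}]
By lemma \ref{lem:klt} and the base point free theorem
\cite[theorem 3.3]{KM}, there is a morphism $h:X\to B$ with connected
fibers such that $K_X+D\sim_\Q h^*A$ with $A$ ample. If $h$ is birational,
take $Z=\emptyset$.

Otherwise, the geometric generic fiber of $h$ is an affine log Calabi-Yau
pair over a field isomorphic to $\IC$. Apply theorem \ref{thm:main} to it,
and let $Z\subset U$ be the closure of the image of the resulting divisor.
The families of affine lines given by lemma \ref{lem:basic}(2) spread out,
so the components of $Z$ are ruled.

Choose an snc compactification $(X_Z,D_Z)$ of $U\setminus Z$ with a
morphism $\mu:X_Z\to X$. Then
\[
K_{X_Z}+D_Z\sim_\Q\mu^*h^*A+E,
\]
where $E$ is effective. By theorem \ref{thm:main} and \eqref{eq:upper}, the
restriction of $E$ to the generic fiber has Iitaka dimension $n-\dim B-r$.
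A section of $mE$ on that fiber extends to a section of $mE+m'\mu^*h^*A$
for all large and divisible $m'$. As $E$ is effective, it then gives a
section of $m'(E+\mu^*h^*A)$. Together with the sections pulled back from
$B$, this yields $\kb(U\setminus Z)\geq n-r$. The reverse inequality is the
easy addition formula.
\end{proof}

\end{document}
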